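\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\begin{center}
{\bf\Large The Blackadar--Handelman theorem\\ and traces on multiplier algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Petzka constructed a simple C*-algebra without bounded traces such that no matrix algebra over its multiplier algebra is properly infinite. We show that the non-unital Blackadar--Handelman theorem fails in a much stronger way. If a separable simple C*-algebra of stable rank one has no bounded quasitrace, then its multiplier algebra has no tracial state at all. In particular, the multiplier algebra of a simple AH algebra can be stably finite and have no tracial state.

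We also determine where the failure occurs. A separable simple C*-algebra of stable rank one is stably isomorphic to a counterexample if and only if it is not regular in the sense of R\o rdam. More generally, regularity and Ng's asymptotic regularity coincide for all separable C*-algebras with a mild cancellation property.
\end{abstract}

\section{Introduction}

Blackadar and Handelman proved that every unital stably finite C*-algebra has a quasitrace \cite{BH}. For a non-unital algebra $B$, one might hope that finiteness of the multiplier algebra $\MM(B)$ produces a bounded quasitrace on $B$. Petzka \cite{Pe} showed that it does not. He constructed a stably commutative $B$ with $\MM(B)$ stably finite, and a simple $B$ with no $M_n(\MM(B))$ properly infinite, neither of which has a non-zero bounded trace. He left open whether the multiplier algebra is stably finite in the simple example.\\

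\noindent Is there at least a trace on $\MM(B)$? In these examples $\MM(B)$ has a quasitrace, which must vanish on $B$. So the missing trace might simply have moved to the corona algebra. Multiplier algebras are rarely exact, and Haagerup's theorem \cite{Ha} does not decide the matter.

Our main result, Theorem \ref{main}, says that a separable simple C*-algebra of stable rank one without bounded quasitraces never has a tracial state on its multiplier algebra. It follows that the multiplier algebra of Petzka's simple example is stably finite and has no tracial state (Corollary \ref{example}). Stable finiteness is the easy half of this statement. Theorem \ref{nonsimple} gives a stably commutative example with the same two properties.

The first stably finite unital C*-algebra without a tracial state was found recently by OpenAI \cite{OAI}, who thereby settled Kaplansky's quasitrace problem. We do not use that result. What is new here is that such algebras arise as multiplier algebras of nuclear C*-algebras, and that in the simple stable rank one case every counterexample to the non-unital Blackadar--Handelman theorem is of this kind. Earlier results that control all traces on a product of C*-algebras assume $\mathcal Z$-stability \cite{Oz} or strict comparison \cite{NR}, and unexpected traces do occur in general \cite{BF,Rob}. We make no comparison assumption.\\

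\noindent Which C*-algebras contain a counterexample? Petzka observed that Ng's asymptotic regularity rules counterexamples out. This property is formally weaker than R\o rdam's regularity. Ng showed that the two agree in the real rank zero setting \cite{Ng}; see also \cite{Bo}. Theorem \ref{regular} shows that they agree for every separable C*-algebra in which small Cuntz classes can be cancelled at infinity, and that they are necessary as well as sufficient for the non-unital theorem. In particular, every separable simple C*-algebra of stable rank one that is not regular is stably isomorphic to an algebra whose multiplier algebra is stably finite and has no tracial state (Corollary \ref{all}).

\section{Preliminaries}

C*-algebras are assumed to be non-zero. Quasitraces are $2$-quasitraces. Bounded quasitraces on exact C*-algebras are traces \cite{Ha,Ki}, and a bounded trace on an ideal extends to a bounded trace on the whole algebra. We write $\Her(a)$ for the hereditary subalgebra generated by a positive element $a$. The normalized partial trace is
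$$\tr_K:M_K(D)\to D,\qquad \tr_K\big((d_{ij})\big)=\frac1K\sum_i d_{ii}.$$
Inequalities involving scalars are understood in the unitization.

\begin{definition}
Let $A$ be separable. Consider the full hereditary subalgebras $B$ of $A\otimes\KK$ that have no non-zero unital quotient and no non-zero bounded quasitrace. We call $A$ \emph{regular} if every such $B$ is stable, and \emph{asymptotically regular} if for every such $B$ some $M_n(B)$ is stable.
\end{definition}

Let $\Cu(A)$ be the Cuntz semigroup, $[a]$ the class of $a\in(A\otimes\KK)_+$, and $\ll$ the relation of compact containment. For separable $A$ there is a largest class $\infty$, and $\sup_k k[a]=\infty$ if $a$ is full. We use the following standard facts.

\begin{itemize}
\item[(C1)] $[x^*x]=[xx^*]$ and $[a+b]\le[a]+[b]$, with equality if $ab=0$. If $a$ is self-adjoint, $b$ is positive and $a\le b+\delta$ with $\delta\ge0$, then $[(a-\delta)_+]\le[b]$.
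\item[(C2)] If $[a]\le[b]$ and $\delta>0$, there is $x$ with $x^*x=(a-\delta)_+$ and $xx^*\in\Her(b)$ \cite{Ro1}.
\item[(C3)] If $y'\ll y\le z$, there is $z_1$ with $y'+z_1\le z\le y+z_1$ \cite[Lemma 7.1]{RW}.
\item[(C4)] For full $b$, the algebra $\Her(b)$ has a non-zero bounded quasitrace if and only if some functional $\lambda$ on $\Cu(A)$ satisfies $0<\lambda([b])<\infty$ \cite[Section 4]{ERS}. If there is no such functional, then for every $x\ll\infty$ there is $k\in\NN$ with $kx\le k[b]$.
\end{itemize}

For the last assertion, it suffices by \cite[Proposition 2.1]{OPR} to check that $f(x)<1$ for every additive, order preserving $f:\Cu(A)\to[0,\infty]$ with $f([b])=1$. The functional $\lambda(y)=\sup_{y'\ll y}f(y')$ is finite on $[b]$, hence zero, and so $f(x)\le\lambda(\infty)=0$.

If $A$ is separable and has stable rank one, more is true.

\begin{itemize}
\item[(S1)] One may take $\delta=0$ in (C2) \cite[Theorem 3]{CEI}.
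\item[(S2)] If $x+z\le y+z'$ and $z'\ll z$, then $x\le y$ \cite[Theorem 4.3]{RW}.
\item[(S3)] Any two classes have an infimum, and $(x\wedge y)+z=(x+z)\wedge(y+z)$ \cite[Theorem 3.8]{APRT}.
\item[(S4)] If $A$ is also simple and non-elementary, then for all $x\in\Cu(A)$ and $n\in\NN$ there is $u$ with $nu\le x\le(n+1)u$. This is a recent theorem of Fu \cite[Theorem B]{Fu}.
\end{itemize}

For simple algebras, the next property was introduced by Bosa and Petzka \cite{BP}.

\begin{definition}
A separable C*-algebra $A$ has \emph{cancellation of small elements at infinity} if $x+y=\infty$ and $x\ll\infty$ in $\Cu(A)$ imply $y=\infty$.
\end{definition}

Stable rank one implies this property: apply (S2) to $\infty+\infty\le y+x$.

Finally, for a positive contraction $b$ and $\delta>0$ we put $b_\delta=(b(\delta-b))_+$. Then
\begin{equation}\label{tail}
[b]\le[b_\delta]+[(b-\delta/2)_+],\qquad [(b-\delta/2)_+]\ll\infty .
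\end{equation}
Moreover, $[b_\delta]$ is the supremum of an increasing sequence of classes $[f(b)]$, where each $f\ge0$ has compact support in $(0,\delta)$.

\section{Motivation}

The result that we improve is the following.

\begin{theorem}[Petzka \cite{Pe}]\label{petzka}
There is a separable, simple, exact, non-unital C*-algebra $B$ with no non-zero bounded trace such that no $M_n(\MM(B))$ is properly infinite.
\end{theorem}

The algebra constructed there is a hereditary subalgebra of the stabilization of a simple AH algebra with diagonal connecting maps. It therefore has stable rank one \cite{EHT}.

For exact $B$, consider three possible versions of the Blackadar--Handelman theorem, each implying the next:
\begin{itemize}
\item[(1)] If no $M_n(\MM(B))$ is properly infinite, then $B$ has a non-zero bounded trace.
\item[(2)] If $\MM(B)$ is stably finite, then $B$ has a non-zero bounded trace.
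\item[(3)] If $\MM(B)$ is stably finite, then $\MM(B)$ has a tracial state.
\end{itemize}
Theorem \ref{petzka} refutes (1) for simple algebras. We shall refute (3).

The hypotheses of (1) and (2) are easy to compare. The implication (a)$\Rightarrow$(b) below is essentially contained in \cite{Bo}.

\begin{proposition}\label{finite}
Let $A$ be separable with cancellation of small elements at infinity. Let $b\in(A\otimes\KK)_+$ be full, put $B=\Her(b)$, and let $n\in\NN$. The following are equivalent:
\begin{itemize}
\item[(a)] $n[b]=\infty$.
\item[(b)] $M_n(B)$ is stable.
\item[(c)] $M_n(\MM(B))$ is properly infinite.
\end{itemize}
If $A$ is simple, they are also equivalent to:
\begin{itemize}
\item[(d)] $M_n(\MM(B))$ is infinite.
\end{itemize}
\end{proposition}

\begin{proof}
Replacing $b$ by $1_n\otimes b$, we may assume $n=1$.

Assume (a). By \cite[Theorem 2.1 and Proposition 2.2]{HR} and (C2), stability follows if for all positive contractions $a,e\in B$ with $ea=a$ there is $c\in B_+$ with $ac=0$ and $[a]\le[c]$. Take $c=(1-e)b(1-e)$. Since $(e-\frac14)_++(1-e)^2\ge\frac14$, we have $\infty=[b]\le[(e-\frac14)_+]+[c]$. Hence $[c]=\infty$, which proves (b).

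The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) are clear. Condition (c) gives $2[b]\le[b]$, and so (a).

If $v\in\MM(B)$ is a non-unitary isometry, choose a non-zero positive $c$ in $(1-vv^*)B(1-vv^*)$. The elements $v^kcv^{*k}$ are mutually orthogonal and equivalent, so $k[c]\le[b]$ for all $k$. If $A$ is simple, this gives (a).
\end{proof}

\section{Well-behaved C*-algebras}

Both of our general theorems depend on the following lemma, which holds in every C*-algebra. It is essential for Theorem \ref{main} that the constant $C$ does not depend on $m$. The proof is a moment estimate in the spirit of \cite{HT}, with the mutually unbiased bases of \cite{WF} in place of random matrices.

\begin{lemma}\label{key}
For $N\in\NN$ and $\varepsilon>0$ there is $C\in\NN$ such that for every $m\in\NN$ there is $K\in\NN$ with the following property. Let $g$ be a positive contraction in a C*-algebra $A$, and let $y_1,\dots,y_{CmK}\in\Cu(A)$ satisfy $[g]\le my_i$ for all $i$. Then there is a positive contraction $t\in M_K(\Her(g))$ with
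$$N[t]\le\sum_i y_i\qquad\text{and}\qquad\tr_K(t)\ge g^2-\varepsilon .$$
\end{lemma}

\begin{proof}
Put $\delta=\varepsilon/4$, choose an integer $C_0\ge8N/\delta$, and let $C=NC_0$. Given $m$, put $R=C_0m^2$, choose a prime $q\ge R$, and let $K=q^R$. Write $D=\Her(g)$ and $g_0=(g-\delta)_+$. We identify $d\in D$ with $1\otimes d\in M_K(D)$.

Let $y_i=[c_i]$. By (C2) there are $x_{i1},\dots,x_{im}\in A\otimes\KK$ with $\sum_\alpha x_{i\alpha}^*x_{i\alpha}=g_0$ and $x_{i\alpha}x_{i\alpha}^*\in\Her(c_i)$. The matrix $h_i=(x_{i\alpha}^*x_{i\beta})_{\alpha,\beta}\in M_m(D)_+$ is equivalent to $\sum_\alpha x_{i\alpha}x_{i\alpha}^*$. Thus
$$[h_i]\le y_i,\qquad\|h_i\|\le m,\qquad\tr_m(h_i)=g_0/m .$$

We will place these matrices in $R$ almost orthogonal subalgebras of $M_K(D)$. The Weyl unitaries $w(v)$, $v\in\mathbb F_q^2$, which are the products of powers of the clock and shift matrices, form an orthonormal basis of $M_q$ with $w(0)=1$. Those indexed by a line through the origin span a maximal abelian subalgebra. Their tensor products $w(v)$, $v\in(\mathbb F_q^2)^R$, form an orthonormal basis of $M_K=M_q^{\otimes R}$. Choose distinct lines $\ell_1,\dots,\ell_R$ through the origin, and put
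$$V_r=\{v\in(\mathbb F_q^2)^R: v_j\in\ell_r\text{ for all }j\ne r\},\qquad \mathcal B_r=\mathrm{span}\{w(v):v\in V_r\}.$$
A non-zero $v$ lies in at most two of the $V_r$. Indeed, if $v_j\ne0$ and $v\in V_r$, then $r=j$ or $\ell_r$ is the line through $v_j$.

The algebra $\mathcal B_r$ is a direct sum of $q^{R-1}$ copies of $M_q$, each of multiplicity one in $M_K$. So it contains a direct sum of $L=\lfloor q/m\rfloor q^{R-1}$ copies of $M_m$, each of multiplicity one, where
$$\frac K{2m}\le L\le\frac Km .$$
Take $RL$ of the matrices $h_i$ and split them into $R$ groups of size $L$. Let $H_r\in\mathcal B_r\otimes D$ be the direct sum of the $r$-th group. Then $\tr_K(H_r)=\frac LKg_0$, and $H_r^2\le mH_r$ gives $\tr_K(H_r^2)\le1$. Write
$$H_r-\tfrac LKg_0=\sum_{v\ne0}w(v)\otimes d_{r,v},$$
where $d_{r,v}=0$ unless $v\in V_r$. By orthonormality, $\sum_vd_{r,v}^*d_{r,v}\le\tr_K(H_r^2)\le1$.

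Put $h=\frac K{RL}\sum_rH_r$. For each $v$, at most two of the $d_{r,v}$ are non-zero. Therefore
$$\tr_K\big((h-g_0)^2\big)\le\Big(\frac K{RL}\Big)^2\cdot2\sum_{r,v}d_{r,v}^*d_{r,v}\le\frac{8m^2}R\le\frac\delta N .$$
By (C1), $[h]$ is at most the sum of the $RL$ classes $y_i$ that were used.

Since $NRL\le CmK$, we can repeat this construction $N$ times with disjoint sets of indices. We obtain $h^{(1)},\dots,h^{(N)}$ with $\sum_j[h^{(j)}]\le\sum_iy_i$. Define
$$s=g_0^2-\sum_{j=1}^N(h^{(j)}-g_0)^2,\qquad t=(s-\delta)_+ .$$
Then $0\le t\le1$. For each $j$,
$$s\le g_0h^{(j)}+h^{(j)}g_0\le\delta+\delta^{-1}(h^{(j)})^2,$$
so $[t]\le[h^{(j)}]$ by (C1). Hence $N[t]\le\sum_iy_i$. Finally,
$$\tr_K(t)\ge\tr_K(s)-\delta\ge g_0^2-2\delta\ge g^2-\varepsilon.\qedhere$$
\end{proof}

We can now say exactly when the non-unital theorem holds. For simple algebras of stable rank one, (ii)$\Rightarrow$(i) below can also be derived from (S4). Our proof needs no divisibility assumption.

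\begin{theorem}\label{regular}
Let $A$ be a separable C*-algebra with cancellation of small elements at infinity, for instance one of stable rank one. The following are equivalent:
\begin{itemize}
\item[(i)] $A$ is regular.
\item[(ii)] $A$ is asymptotically regular.
\item[(iii)] If $B$ is a full hereditary subalgebra of $A\otimes\KK$ with no non-zero unital quotient, and no $M_n(\MM(B))$ is properly infinite, then $B$ has a non-zero bounded quasitrace.
\end{itemize}
If $A$ is simple, they are also equivalent to:
\begin{itemize}
\item[(iv)] If $B$ is stably isomorphic to $A$ and $\MM(B)$ is stably finite, then $B$ has a non-zero bounded quasitrace.
\end{itemize}
\end{theorem}

\begin{proof}
The algebras stably isomorphic to $A$ are, up to isomorphism, the full hereditary subalgebras of $A\otimes\KK$. For unital $B$, statement (iv) is the theorem of Blackadar and Handelman. So Proposition \ref{finite} shows that (ii) is equivalent to (iii), and to (iv) if $A$ is simple. Clearly (i) implies (ii).

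Assume (ii). To prove (i), it is enough to show that a full hereditary subalgebra $\Her(d)$ of $A\otimes\KK$ is stable whenever some $M_m(\Her(d))$ is stable. In other words, we assume that $\|d\|\le1$ and $m[d]=\infty$, and we must show that $[d]=\infty$.

By \eqref{tail} and cancellation, $m[d_\delta]=\infty$ for all $\delta>0$. Given $x\ll\infty$ and $\delta>0$, there is therefore a function $f\ge0$ with compact support in $(0,\delta)$ such that $x\le m[f(d)]$. Choosing the supports successively closer to $0$, we obtain the following:
\begin{itemize}
\item[$(*)$] For any sequence of classes $x_i'\ll\infty$ there are classes $y_i$ with $x_i'\le my_i$ and $\sum_iy_i\le[d]$.
\end{itemize}

Let $e\in A\otimes\KK$ be a strictly positive contraction, and put $x_j=[(e-1/j)_+]$. Let $g_j\in C^*(e)$ be a positive contraction with $[g_j]\ll\infty$ that acts as a unit on $(e-1/j)_+$. Let $C_j$ and $K_j$ be given by Lemma \ref{key} for $N=j$, $\varepsilon=\frac12$ and our $m$. If $t$ is as in the conclusion of that lemma for $g=g_j$, then
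$$x_j\le[(g_j^2-\tfrac12)_+]\le[\tr_{K_j}(t)]\le K_j[t],\qquad [t]\le K_j[g_j]\ll\infty .$$
Use $(*)$ for a sequence in which each $[g_j]$ is repeated $C_jmK_j^2$ times. We can then apply the lemma $K_j$ times to $g_j$, never using an index $i$ twice. Let $z_j$ be the sum of the $K_j$ classes $[t]$ so obtained. Then
$$K_jx_j\le K_jz_j,\qquad z_j\ll\infty,\qquad\sum_jjz_j\le[d].$$

Choose orthogonal positive contractions $b_j\in A\otimes\KK$ with $[b_j]=z_j$. Put $b=\sum_j2^{-j}b_j$ and $B=\Her(b)$. An ideal of $A\otimes\KK$ that contains infinitely many $b_j$ contains $e$. Hence $b$ is full. In a unital quotient of $B$ the image of $b$ is invertible, so all but finitely many $b_j$ map to zero, and the quotient is zero. If a functional $\lambda$ is finite on $[b]$, then $\lambda(x_j)\le\lambda(z_j)\to0$. As $x_j$ increases to $\infty$, this forces $\lambda=0$. So $B$ has no non-zero bounded quasitrace.

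By (ii), there is $n$ with
$$\infty=n[b]\le n(z_1+\dots+z_n)+[d].$$
Cancelling the first summand gives $[d]=\infty$.
\end{proof}

\section{A non-simple example}

To exclude traces on a multiplier algebra, we need to control all traces on a product of matrix algebras of unbounded size. We use the existence of quantum expanders \cite{Has,Pi} in the following form. There are $d\in\NN$ and $\kappa>0$ such that for every $K$ there are unitaries $u_1,\dots,u_d\in M_K$ with
\begin{equation}\label{gap}
\|x-\tr_K(x)1\|_2^2\le\kappa\sum_{i=1}^d\|u_ixu_i^*-x\|_2^2\qquad(x\in M_K).
\end{equation}
Here $\|\cdot\|_2$ is the normalized Hilbert--Schmidt norm.

The proof of the next proposition combines \eqref{gap} with the convexity argument familiar from the theory of invariant means; compare \cite{Oz}. Spectral gap has recently been applied to commutators of matrices in \cite{Tr}, and to stable finiteness of tensor products in \cite{Oz2}.

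\begin{proposition}\label{partial}
Let $D_n$ be C*-algebras, let $K_n\in\NN$, and let $\sigma$ be a bounded trace on $\prod_nM_{K_n}(D_n)$. Then for every element $(a_n)_n$ of this product,
$$\sigma\big((a_n)_n\big)=\sigma\big((1\otimes\tr_{K_n}(a_n))_n\big).$$
\end{proposition}

\begin{proof}
After extending $\sigma$, we may assume that the $D_n$ are unital. Let $\varepsilon>0$. Let $D$ be unital, and let $a\in M_K(D)$ be a self-adjoint contraction with $\tr_K(a)=0$. We claim that there are self-adjoint $b_1,\dots,b_d\in M_K(D)$ of norm at most $\kappa/\varepsilon$ such that
\begin{equation}\label{comm}
a\le2\varepsilon+\sum_{i=1}^d(u_ib_iu_i^*-b_i).
\end{equation}

Let $\varphi$ be a state on $M_K(D)$, and put $S=\sum_i\|\varphi\circ\mathrm{Ad}\,u_i-\varphi\|$. The standard form of $M_K\otimes D^{**}$ is $L^2(M_K)\otimes L^2(D^{**})$. Let $\xi$ be the vector in its positive cone that represents $\varphi$. The Powers--St\o rmer inequality gives $\sum_i\|u_i\xi u_i^*-\xi\|^2\le S$. Let $\eta$ be the orthogonal projection of $\xi$ onto $1\otimes L^2(D^{**})$. By \eqref{gap}, $\|\xi-\eta\|^2\le\kappa S$. Since $\tr_K(a)=0$, we have $\langle a\eta,\eta\rangle=0$. Hence
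$$\varphi(a)\le2\|\xi-\eta\|\le2\sqrt{\kappa S}\le\varepsilon+\frac\kappa\varepsilon S .$$
This says that
$$\sup_\varphi\ \inf_{b_1,\dots,b_d}\ \varphi\Big(a-\sum_i(u_ib_iu_i^*-b_i)\Big)\le\varepsilon,$$
where the $b_i$ range over the self-adjoint elements of norm at most $\kappa/\varepsilon$. The state space is weak* compact and convex, so the minimax theorem lets us interchange the supremum and the infimum. This proves \eqref{comm}.

The constants in \eqref{comm} do not depend on $K$ or $D$. Applying it in each coordinate, we see that $\sigma((a_n)_n)\le2\varepsilon\|\sigma\|$ for every sequence of self-adjoint contractions with $\tr_{K_n}(a_n)=0$. The same holds for $(-a_n)_n$, and $\varepsilon$ is arbitrary. The result follows by linearity.
\end{proof}

The finiteness argument in the following example is of the kind used by Villadsen, R\o rdam and Petzka.

\begin{theorem}\label{nonsimple}
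There is a separable C*-algebra $B$, stably isomorphic to a unital commutative C*-algebra, such that $\MM(B)$ is stably finite and has no tracial state.
\end{theorem}

\begin{proof}
Put $N_k=4^{k+3}$, $d_k=kN_k$ and $X=\prod_{k\ge1}\CC P^{d_k}$. Let $L_k$ be the tautological line bundle of the $k$-th factor, and let $E_k$ be the direct sum of $N_k$ copies of $L_k$. Let $Q_k\in C(X,\KK)$ be mutually orthogonal projections representing the $E_k$, whose sum $Q$ converges strictly. Put $B=QC(X,\KK)Q$. Then $\MM(B)$ contains the unital subalgebra
$$\prod_kQ_kBQ_k\cong\prod_kM_{N_k}(C(X)).$$

We first show that there is no tracial state. The $N_k\times N_k$ matrices of corank $r$ form a manifold of complex codimension $r^2$, and
$$d_k+d_{k+1}=(5k+4)N_k<(N_k/2)^2 .$$
By transversality, there is a bundle map $L_k^{\oplus N_k}\to L_{k+1}^{\oplus N_k}$ over $\CC P^{d_k}\times\CC P^{d_{k+1}}$ of rank greater than $N_k/2$ at every point. By compactness, its $N_k/2$ largest singular values are bounded below. Functional calculus therefore gives a contractive bundle map $s_k$ for which $t_k=s_k^*s_k$ satisfies $\tr_{N_k}(t_k)\ge\frac12$.

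The bundle $E_{k+1}$ is the sum of four copies of $L_{k+1}^{\oplus N_k}$. Map into the $j$-th copy by $s_k$, and sum over $k$. This gives $v_1,\dots,v_4\in\MM(B)$ with
$$v_j^*v_j=t:=\sum_kt_k,\qquad\sum_jv_jv_j^*\le1 .$$
A tracial state $\sigma$ on $\MM(B)$ would satisfy $\sigma(t)\le\frac14$. But $\sigma(t)\ge\frac12$ by Proposition \ref{partial}.

Now suppose that $M_n(\MM(B))$ is infinite. As in the proof of Proposition \ref{finite}, $M_n(B)$ contains infinitely many orthogonal, equivalent copies of a non-zero positive element $c$. For some $j\ge n$, the function $c$ vanishes nowhere on a set of the form $Y=\{\mathrm{pt}\}\times\prod_{k>j}\CC P^{d_k}$. So $c|_Y$ is full in $C(Y,\KK)$. Consequently, for each $\rho\in\NN$ there is $l>j$ such that the bundle
$$F=\bigoplus_{k\le l}E_k^{\oplus n}\big|_Y$$
has a trivial subbundle of rank $\rho$. Since $nN_k\le d_k$ for $k>j$, the Chern class of $F$ of index $n\sum_{j<k\le l}N_k$ is non-zero. Hence $\rho\le n\sum_{k\le j}N_k$. This is impossible for large $\rho$.
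\end{proof}

\section{The simple case}

In the example above, the matrix algebras and the maps $s_k$ were built in. In a simple C*-algebra of stable rank one, the matrix algebras come from (S4) and the maps come from Lemma \ref{key}. The next lemma supplies the classes $y_i$ that Lemma \ref{key} requires. It expands a multiple of an infimum as in \cite{APRT} and \cite{Fu}.

\begin{lemma}\label{split}
Let $A$ be separable and of stable rank one. Let $k,M\in\NN$, and let $u',u,z\in\Cu(A)$ satisfy $u'\ll u$ and $Mku\le kz$. Then there are $y_1,\dots,y_M\in\Cu(A)$ with
$$\sum_iy_i\le z\qquad\text{and}\qquad ku'\le2ky_i\ \text{ for all }i.$$
\end{lemma}

\begin{proof}
Choose $u'\ll u''\ll u$, and put $y=z\wedge u''$. By (S3),
$$2ky=\bigwedge_{j=0}^{2k}\big(jz+(2k-j)u''\big).$$
Every term on the right dominates $ku''$. For $j\le k$ this is clear, and for $j\ge k$ it follows from $ku''\le kz$. Thus $ku'\ll2ky$, and there is $y_1\ll y$ with $ku'\le2ky_1$.

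By (C3) there is $z_1$ with $y_1+z_1\le z\le y+z_1$. Then
$$(M-1)ku+ku\le kz\le kz_1+ku'' ,$$
so $(M-1)ku\le kz_1$ by (S2). The lemma follows by induction on $M$.
\end{proof}

We are ready for the main result.

\begin{theorem}\label{main}
Let $B$ be a separable, simple C*-algebra of stable rank one with no non-zero bounded quasitrace. Then $\MM(B)$ has no tracial state. If in addition no $M_n(B)$ is stable, then $\MM(B)$ is stably finite.
\end{theorem}

\begin{proof}
The second statement is contained in Proposition \ref{finite}. For the first, note that $B$ is non-unital by the Blackadar--Handelman theorem. The case $B\cong\KK$ is clear, so we assume that $B$ is non-elementary. Suppose that $\sigma$ is a tracial state on $\MM(B)$. Let $C$ be the constant of Lemma \ref{key} for $N=32$ and $\varepsilon=\frac1{32}$.\\

\noindent\emph{Two sequences in $B$.} Fix a strictly positive contraction $b\in B$. Call a sequence of positive contractions \emph{separated} if it has the form $(f_n(b))_n$, where the $f_n$ have pairwise disjoint compact supports in $(0,1]$ that tend to $0$. If $(a_n)$ and $(b_n)$ are separated and $v_n\in\overline{b_nBa_n}$ is a bounded sequence, then $\sum_nv_n$ converges strictly in $\MM(B)$. All infinite sums below are of this kind.

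Take a locally finite partition of unity on $(0,1]$ in which only consecutive supports meet, and split it into its even and odd terms. One of the two halves gives a separated sequence $(a_n)$ with $\sigma(\sum_na_n)\ge\frac12$. Put $a_n'=(a_n-\frac14)_+$ and $x_n=[a_n]$. Then $[a_n']\ll x_n\ll\infty$ and
\begin{equation}\label{lower}
\sigma\Big(\sum_na_n'\Big)\ge\frac14 .
\end{equation}

For each $\delta>0$ the element $b_\delta$ is non-zero, because $B$ is non-unital, and so it is full. By \eqref{tail}, a functional that is finite on $[b_\delta]$ is finite on $[b]$, and hence is zero. By (C4), for each $x\ll\infty$ there is therefore $k$ with $kx\le k[b_\delta]$. Applying this to some $x'$ with $x\ll x'\ll\infty$, we even get $kx\le k[f(b)]$ for a function $f$ with compact support in $(0,\delta)$. So we can recursively choose a separated sequence $(b_n)$ and numbers $k_n\in\NN$ with
\begin{equation}\label{stable}
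2Ck_nx_n\le k_n[b_n].
\end{equation}

\noindent\emph{The construction for a fixed $n$.} Write $k=k_n$, and let $K=K_n$ be given by Lemma \ref{key} for $m=2k$. By (S4) there is $u\in\Cu(B)$ with
$$Kku\le x_n\le2Kku .$$
By (S1) there is $c\in B_+$ with $[c]=ku$ such that, with $D_n=\Her(c)$, the algebra $M_K(D_n)$ embeds into $\Her(a_n)$ by a map that preserves Cuntz classes. We regard it as a subalgebra.

Since $[a_n']\ll2K[c]$, there is $\gamma>0$ with $[a_n']\le2K[(c-\gamma)_+]$. Let $g_n\in C^*(c)$ be a positive contraction with $[g_n]\ll[c]$ that acts as a unit on $(c-\gamma)_+$. Put $G_n=1_K\otimes g_n$. By (S1) there are contractions $r_{n,1},r_{n,2}\in\Her(a_n)$ with
\begin{equation}\label{two}
a_n'=r_{n,1}^*r_{n,1}+r_{n,2}^*r_{n,2},\qquad G_nr_{n,i}=r_{n,i}.
\end{equation}

Choose $u'\ll u$ with $[g_n]\le ku'$, and put $M=CmK=2CkK$. By \eqref{stable},
$$Mku=2Ck\cdot Kku\le2Ckx_n\le k[b_n].$$
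Lemma \ref{split} gives $y_1,\dots,y_M$ with $\sum_iy_i\le[b_n]$ and $[g_n]\le my_i$. Lemma \ref{key} then gives a positive contraction $t_n\in M_K(D_n)$ with
\begin{equation}\label{tn}
32[t_n]\le[b_n],\qquad\tr_K(t_n)\ge g_n^2-\tfrac1{32}.
\end{equation}
By (S1) there are $v_{n,1},\dots,v_{n,32}\in B$ such that $v_{n,j}^*v_{n,j}=t_n$ and the $v_{n,j}v_{n,j}^*$ are mutually orthogonal elements of $\Her(b_n)$.\\

\noindent\emph{The contradiction.} In $\MM(B)$, put $t=\sum_nt_n$, $G=\sum_nG_n$, $v_j=\sum_nv_{n,j}$ and $r_i=\sum_nr_{n,i}$. Then $v_j^*v_j=t$ and $\sum_jv_jv_j^*\le1$, so $\sigma(t)\le\frac1{32}$.

Strict summation embeds $\prod_nM_{K_n}(D_n)$ into $\MM(B)$. Proposition \ref{partial} and \eqref{tn} give
$$\sigma(G^2)\le\sigma\Big(\sum_n1\otimes\tr_{K_n}(t_n)\Big)+\frac1{32}=\sigma(t)+\frac1{32}\le\frac1{16}.$$
By \eqref{two}, $r_ir_i^*\le G^2$. Hence
$$\sigma\Big(\sum_na_n'\Big)=\sigma(r_1r_1^*)+\sigma(r_2r_2^*)\le\frac18,$$
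which contradicts \eqref{lower}.
\end{proof}

\begin{corollary}\label{three}
For a separable, simple, exact C*-algebra $B$ of stable rank one, exactly one of the following holds:
\begin{itemize}
\item[(a)] $B$ has a non-zero bounded trace.
\item[(b)] Some matrix algebra over $B$ is stable.
\item[(c)] $\MM(B)$ is stably finite and has no tracial state.
\end{itemize}
\end{corollary}

\begin{proof}
In case (a), $\MM(B)$ has a tracial state. In case (b), some $M_n(\MM(B))$ is properly infinite. So the cases exclude one another. If (a) and (b) fail, then $B$ has no non-zero bounded quasitrace by exactness, and Theorem \ref{main} gives (c).
\end{proof}

\begin{corollary}\label{example}
There is a separable, simple AH algebra $B$ of stable rank one, with an approximate unit of projections, such that $\MM(B)$ is stably finite and has no tracial state. Thus $\MM(B)$ has normalized quasitraces, and none of them is a trace.
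\end{corollary}

\begin{proof}
The algebra constructed for Theorem \ref{petzka} is of this type, and it satisfies neither (a) nor (b) of Corollary \ref{three}. The quasitraces exist by \cite{BH}.
\end{proof}

\begin{corollary}\label{all}
Let $A$ be a separable, simple C*-algebra of stable rank one. Then $A$ fails to be regular if and only if it is stably isomorphic to a C*-algebra $B$ with no non-zero bounded quasitrace, such that $\MM(B)$ is stably finite and has no tracial state.
\end{corollary}

\begin{proof}
Stable rank one is invariant under stable isomorphism. Combine Theorem \ref{regular} with Theorem \ref{main}.
\end{proof}

Corollary \ref{all} applies, for instance, to R\o rdam's simple AH algebras that are not stable although some matrix algebra over them is \cite{Ro2}. For a separable, simple, exact C*-algebra $A$ of stable rank one, statements (1), (2) and (3) of Section 3 thus stand or fall together: each holds throughout the stable isomorphism class of $A$ precisely when $A$ is regular. We have not been able to remove the cancellation hypothesis from Theorem \ref{regular}, and we do not know how far stable rank one can be weakened in Theorem \ref{main}.

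\end{document}
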